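# Quillen's conjecture on the cotangent complex fails in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quillen conjectured in 1970 that a cotangent complex of finite flat dimension has flat dimension at most two. Over any field of characteristic zero, and for every even $n\ge4$, we construct a surjection of local rings whose cotangent complex has flat dimension exactly $n$. The examples come from a theorem that determines which exterior algebras occur as Koszul homology. That theorem also disproves the grade conjecture for quasi-complete intersection ideals and answers several other questions on free resolutions.

## 1. Introduction

If $(f,g)$ is a pair of exact zero divisors in a local ring $Q$, then $R=Q/(f)$ is resolved by the Tate construction $Q\langle y,t\mid \partial y=f,\ \partial t=gy\rangle$. Şega and Sireeshan [SS] use this to pass from minimal resolutions over $Q$ to minimal resolutions over $R$. The Tate construction is an infinite resolution, but it has only finitely many variables.

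The same holds for *quasi-complete intersection* (q.c.i.) ideals. These are the ideals whose Koszul homology is the exterior algebra on a free $R$-module in degree one. Equivalently, the André–Quillen homology $D_i(R/Q;-)$ vanishes for $i\ge3$ [BMR, AHS]. In characteristic zero, the following conjecture predicts that no other quotient has a resolution with finitely many variables.

**Conjecture** (Quillen [Qu, §5]). *Let $Q\to R$ be a homomorphism of noetherian rings, essentially of finite type. If the cotangent complex $\mathbb L_{R/Q}$ has finite flat dimension, then its flat dimension is at most two.*

The conjecture is known in the following cases:

- $R$ has finite flat dimension over $Q$ (Avramov–Halperin [AH] in characteristic zero, Avramov [Av3] in general; see also Briggs–Iyengar [BI]);
- $Q$ or $R$ is locally a complete intersection [Av3];
- $R$ is an algebra retract of $Q$ (Avramov–Iyengar [AI]);
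- $R$ has positive characteristic (Schürg [Sc], who also describes the contributions of Turner and Liu).

We show that it is false in characteristic zero. Throughout, $k$ is any field of characteristic zero.

**Theorem A.** *For every even $n\ge4$ there is a surjection $Q\to R$ of local $k$-algebras, essentially of finite type, with the following property. The complex $\mathbb L_{R/Q}$ is quasi-isomorphic to a complex of free $R$-modules of ranks $2n-2$, $n-1$, $1$ in degrees $1$, $2$, $n$, and zero in all other degrees. In particular $D_n(R/Q;R)\cong R$, while $D_i(R/Q;-)=0$ for all $i>n$.*

This follows from a realization theorem. Let $\Lambda=\bigwedge_k(z_1,\dots,z_h)$, where $h\ge1$ and $z_i$ has positive odd degree $d_i$. Put $c=\sum d_i$ and define integers $\chi_j$ by
$$\prod_{i=1}^h(1+t^{d_i})=(1+t)\sum_{j=1}^{c}\chi_j\,t^{j-1}.$$

**Theorem B.** *Suppose $\chi_j>0$ for $1\le j\le c$. Then there is a local ring $(Q,\mathfrak n)$, module-finite over $k[f_1,\dots,f_c]_{(f)}$, such that:*

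1. *$R=Q/(f)$ has the form $k\ltimes V$ with $2\le\dim_kV<\infty$;*
2. *the Koszul complex $\operatorname{Kos}(f;Q)$ is quasi-isomorphic to $R\otimes_k\Lambda$ as a commutative dg algebra, so that $H(f;Q)\cong R\otimes_k\Lambda$;*
3. *$f_1,\dots,f_c$ are linearly independent in $\mathfrak n/\mathfrak n^2$, $\operatorname{depth}Q=0$, and $\dim Q=c-1$.*

The hypothesis is also necessary. Suppose $R\otimes_k\Lambda$ is the Koszul homology of a sequence in a noetherian ring, with $R\neq0$. After localizing at a minimal prime of $R$, the partial Euler characteristics are $\operatorname{length}(R)\chi_j$. They are positive for $1\le j\le c$ by the theorem of Serre and Lichtenbaum [Li].

**Corollary C.** *The following exist over $k$.*

1. *For every $c\ge2$, a q.c.i. ideal of grade $0$ and height $c-1$, primary to the maximal ideal. The quotient is a nonzero totally reflexive module of finite length over a ring that is not Cohen–Macaulay.*
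2. *A finitely generated module over a local ring with Betti numbers $20,16,12,16,20,16,12,16,\dots$*
3. *A finitely generated module of finite projective dimension over a complete intersection of codimension two that is not Tor-rigid.*
4. *For every even $n\ge4$, a local ring whose homotopy Lie algebra has a nonzero central element of degree $n$.*

Part (1) disproves the conjecture of Avramov, Henriques and Şega that $\operatorname{grade}_QR=\dim Q-\dim R$ for q.c.i. ideals. They proved this equality for exact ideals and for graded ideals [AHS, §4]. Part (2) answers Avramov's question whether Betti numbers are eventually nondecreasing, and Ramras's question whether bounded Betti numbers are eventually constant [Av2, §4.3].

In (3) the codimension is optimal by Lichtenbaum's theorem for hypersurfaces [Li]; rigidity over general rings was disproved by Heitmann [He]. Part (4) answers the question, going back to Jacobsson [Ja] and [AH], whether the centre and the radical lie in degrees at most two. To my knowledge all four problems were open.

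**Method.** We construct a family of dg algebras over $\mathbb A^c$ with fibre $R\otimes_k\Lambda$ at the origin. Every other fibre will have homology only in degrees $0$ and $1$, and the generic fibre will be acyclic. The acyclicity lemma then shows that the family resolves an ordinary ring $Q$.

Section 2 builds a family whose unwanted homology lies in a square-zero ideal. Section 3 removes that homology in degrees $\ge2$. Section 4 makes the generic fibre acyclic.

The use of general position on the punctured spectrum is in the spirit of Bruns [Br]. Ma's counterexamples to conjectures of Peskine and Szpiro [Ma] suggested looking at ungraded constructions, but they are not used in the proof.

**Notation.** Gradings are homological, with $X[1]_j=X_{j-1}$. "Algebra" means graded-commutative dg algebra. Put
$$P=k[f_1,\dots,f_c],\qquad \mathbb K=\operatorname{Frac}P,\qquad U=\operatorname{Spec}P\smallsetminus\{(f)\}.$$
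For $x\in U$, let $O_x$ be the completed local ring at $x$ and $\kappa(x)$ its residue field. At the generic point, $O_x=\mathbb K$. For a complex $X$ over $P$, write
$$X_x=O_x\otimes_PX,\qquad X(x)=\kappa(x)\otimes^{\mathbf L}_PX,\qquad X(0)=k\otimes_P^{\mathbf L}X.$$
We write $\Lambda_O=O\otimes_k\Lambda$, with zero differential.

In Sections 2–4 we assume the hypothesis of Theorem B. Put $\lambda_j=\dim_k\Lambda_j$ and $\chi_0=\chi_{c+1}=0$. Then
$$\lambda_j=\chi_j+\chi_{j+1}>0\qquad(0\le j\le c).$$

## 2. A first approximation

Let $O$ be $P$ or some $O_x$. A *weighted algebra* over $O$ is an algebra with a second grading $G=\bigoplus_{w\ge0}G^{(w)}$, preserved by the differential. We require that $G^{(0)}=O$ and that each $G^{(w)}$ be a bounded complex of finite free modules in degrees $\ge0$. It is *free* if its underlying graded algebra is free graded-commutative on homogeneous variables.

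The *level* of a homogeneous element is its weight minus its degree. Levels add under multiplication, and the differential raises level by one. We give $\Lambda$ the weight equal to its degree, so that $\Lambda$ has level $0$.

We use two standard facts.

**(W1)** Every map $\Gamma\to G$ of weighted algebras extends to a quasi-isomorphism $\Gamma[Y]\to G$. One proceeds by induction on $w$. The variables of weight $w$ are a basis of a finite free complex homotopy equivalent to the weight $w$ part of the mapping cone obtained so far. If $O$ is local, we take this complex minimal. The new variables then correspond to a basis of the homology of its closed fibre.

**(W2)** A map of free weighted algebras is a quasi-isomorphism in weights $\le w$ if and only if the induced map on indecomposables is. To see this, filter by word length and induct on weight, using that symmetric powers preserve homotopy equivalences in characteristic zero. Consequently, a quasi-isomorphism of free weighted algebras over $\Lambda_O$ induces a quasi-isomorphism on derivations into $\Lambda_O$ of any fixed weight: filter $\Lambda$ by the ideals $\Lambda_{\ge j}$.

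### The tower

We construct free weighted $P$-algebras $G_n$ with maps $\alpha_n:G_n\to\Lambda_P$. Start with $G_0=\Lambda_P$ and $\alpha_0=\mathrm{id}$.

Given $G_n$, consider the complex of $P$-linear derivations $G_n\to\Lambda_P$ that lower weight by $n+1$. It is a bounded complex of finite free modules. Choose cycles $\theta_1,\dots,\theta_r$ generating its homology in degree $-1$.

Let $V_{n+1}$ be a vector space with basis $v_{il}$ ($1\le i\le c$, $1\le l\le r$), placed in degree $0$ and weight $n+1$. Define
$$G'_{n+1}=G_n\ltimes(V_{n+1}\otimes_k\Lambda_P),\qquad d(g,m)=(dg,\eta(g)),\qquad \eta(g)=\sum_{i,l}v_{il}\otimes f_i\theta_l(g).$$
By (W1), choose a quasi-isomorphism $G_{n+1}\to G'_{n+1}$ with $G_{n+1}$ free. Let $\alpha_{n+1}$ be the composite $G_{n+1}\to G_{n+1}'\to G_n\to\Lambda_P$.

Since $\eta$ vanishes modulo $(f)$, induction gives a quasi-isomorphism, compatible with the maps to $\Lambda$,
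$$G_n(0)\to R_n\otimes_k\Lambda,\qquad R_n=k\ltimes(V_1\oplus\dots\oplus V_n).\tag{2.1}$$
Induction also shows that $G_n$ is acyclic in weights $>n+c$, and that all its fibres have homology in degrees $\le c$.

**Lemma 2.1.** *For $n\ge0$ and $x\in U$ there is a quasi-isomorphism of weighted algebras $\rho:O_x[Y_0,Y_+]\to(G_n)_x$ such that*

- *the variables in $Y_0$ have degree $0$ and weights in $[1,n]$;*
- *the variables in $Y_+$ have positive degree and level $\ge n$.*

*Proof.* For $n=0$ take the identity. Assume the statement for $n$, and put
$$O=O_x,\quad\kappa=\kappa(x),\quad S=O[Y_0],\quad\Gamma=O[Y_0,Y_+],\quad N=\kappa\otimes_O(\Gamma/S).$$
The complex $N$ lies in positive degrees and in levels $\ge n$.

Every derivation $\Gamma\to\Lambda_O$ lowering weight by $n+1$ vanishes on $S$. So a cycle among these derivations induces a map $H(N)\to\Lambda_\kappa$, which depends only on its homology class.

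*Step 1: $\eta\rho$ is injective on the level $n$ part of $H(N)$.* Some $f_i$ is a unit in $O$. By (W2), the $\theta_l\rho$ generate the degree $-1$ homology of the corresponding derivation complex of $\Gamma$. So it suffices to detect each nonzero homogeneous class $a$ of level $n$ by some derivation cycle $\theta$ of degree $-1$ and weight $-(n+1)$.

If $n=0$, then $a\in\Lambda_\kappa$. Among the generators occurring in $a$, choose $z_i$ of least degree. Choose $0\ne\mu\in\Lambda_{d_i-1}$ and put $\theta=\mu\,\partial/\partial z_i$. No generator occurring in $\mu$ occurs in $a$, so $\theta(a)\ne0$.

Suppose $n\ge1$, and let $j$ be the degree of $a$. Then $1\le j\le c$, because $H_j(N)=H_j(G_n(x))$ for $j\ge2$. All variables have positive level. Hence $\alpha_n\rho$ kills them, and $a$ is represented by a nonzero linear combination of variables in $Y_+$.

Choose a variable $y$ occurring in this combination, and choose $0\ne\mu\in\Lambda_{j-1}$. Let $\theta$ be the derivation that sends $y$ to $\mu$ and the other variables to $0$. It vanishes on every monomial except $y$. It is a cycle, because $d\Gamma$ lies in levels $\ge n+1$. Finally, $\theta(a)\ne0$.

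*Step 2: the degree zero variables.* Let $\Gamma'=\Gamma\ltimes(V_{n+1}\otimes\Lambda_O)$, with differential twisted by $\eta\rho$. It maps quasi-isomorphically to $(G'_{n+1})_x$. For $N'=\kappa\otimes(\Gamma'/S)$ there is an exact sequence
$$0\to V_{n+1}\otimes\Lambda_\kappa\to N'\to N\to0.$$
Its left term has level $n+1$, and its connecting map is $\eta\rho$. By Step 1, $H(N')$ lies in levels $\ge n+1$. Also, $H_0(N')$ is a quotient of $\kappa\otimes V_{n+1}$.

Form $S'$ by adjoining to $S$ variables of degree $0$ and weight $n+1$ that map to a basis of $H_0(N')$. The surjection $\kappa\otimes(S'/S)\to H_0(N')$ has kernel in weights $\ge n+2$. Therefore
$$H\bigl(\kappa\otimes\operatorname{cone}(S'\to\Gamma')\bigr)\text{ lies in positive degrees and levels }\ge n+1.\tag{2.2}$$
This property depends only on the map $S'\to H_0(\Gamma')$. So it also holds for a lift $S'\to(G_{n+1})_x$ of that map.

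*Step 3: the remaining variables.* Apply (W1) to this lift. Suppose the variables $Y_{<w}$ adjoined in weights $<w$ have positive degree and level $\ge n+1$.

The weight $w$ part of $S'[Y_{<w}]/S'$ is spanned by products of at least two variables, at least one of them in $Y_{<w}$. So it has positive degree and level $\ge n+2$. By (2.2) and the long exact sequence of cones, the variables adjoined in weight $w$ have positive degree and level $\ge n+1$. ∎

### A square-zero extension

Let $G^\flat\subset G_c$ be the subalgebra generated by the variables of weight $\le c$. Define
$$\overline G=G_c/G_c^{(>2c)},\qquad \tilde A=G^\flat/(G^\flat)^{(>2c)},\qquad I=\tilde A^{(>c)},\qquad A=\tilde A/I,\qquad M_0=\overline G/\tilde A.$$
These are bounded complexes of finite free $P$-modules, and $G_c\to\overline G$ is a quasi-isomorphism.

For weight reasons $I^2=0$, the complex $M_0$ is a dg $A$-module, and $\overline G=\tilde A\ltimes M_0$ as a graded algebra. The differential of $\overline G$ has the form
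$$d(a,m)=(da+\epsilon_0m,\ dm)\tag{2.3}$$
for a map of dg $A$-modules $\epsilon_0:M_0\to I[1]$.

The map $\alpha_c$ factors through $A$, so $\Lambda_P$ is a dg $A$-module. We regard $P$ as an $A$-module through the projection to weight $0$.

**Lemma 2.2.** *Let $x\in U$.*

1. *$\tilde A(x)$ and $A(x)$ have homology only in degree $0$, and $M_0(x)$ only in degrees $0,\dots,c$.*
2. *$(\Lambda_P)_x\cong\bigoplus_jO_x[j]^{\lambda_j}$ in the derived category of $A_x$.*

*Proof.* Apply Lemma 2.1 with $n=c$. The variables in $Y_+$ have weight $>c$, so $S=O_x[Y_0]\to G^\flat_x$ is a quasi-isomorphism in weights $\le c$. Both algebras are generated in those weights, so by (W2) it is a quasi-isomorphism. This gives (1).

Restriction along the quasi-isomorphism $S/S^{(>c)}\to A_x$ is an equivalence of derived categories. The variables in $Y_0$ have positive level, so they act as zero on $\Lambda_{O_x}$. This gives (2). ∎

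## 3. Removing higher homology

From now on, modules and maps need not respect weights. Let $\mathcal D$ be the derived category of dg $A$-modules whose total homology is finitely generated over $P$. Define $\mathcal D_x$ likewise for $A_x$.

Every object has a bounded below semifree resolution with finitely many generators in each degree. Hence the Hom modules in $\mathcal D$ are finitely generated over $P$ and commute with base change to $O_x$.

A *pair* is a morphism $\mathbf M=(\epsilon:M\to I[1])$ in $\mathcal D$. Represent $M$ by a resolution as above and $\epsilon$ by a chain map. Formula (2.3) then defines an algebra
$$G(\mathbf M)=\tilde A\ltimes M.$$
A quasi-isomorphism of modules over $I[1]$ induces one of algebras. Changing $\epsilon$ by a homotopy $s$ gives an isomorphic algebra, via $(a,m)\mapsto(a+sm,m)$. This map is multiplicative because $I^2=0$ and $IM=0$.

Thus $G(\mathbf M)$ depends, up to quasi-isomorphism, only on the isomorphism class of $M$ over $I[1]$. The same holds after base change to $k$ or $\mathbb K$.

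We regard pairs as objects of the category of arrows of $\mathcal D$, and we identify $X\in\mathcal D$ with the arrow $X\to0$. Thus $\mathbf M\oplus X=(M\oplus X,(\epsilon,0))$, and
$$\operatorname{Hom}(X,\mathbf M)=\{\iota:X\to M\mid\epsilon\iota=0\},\qquad \operatorname{Hom}(\mathbf M,X)=\operatorname{Hom}(M,X).$$
In the category of arrows of $\mathcal D_x$, idempotents split and endomorphism rings are finite over the complete local ring $O_x$. So the Krull–Schmidt theorem holds there, and direct summands can be cancelled. A morphism is *locally split* if it is split at every $x\in U$.

Put $E=\operatorname{Hom}_P(A,P)$. Its fibres over $U$ have homology only in degree $0$. By adjunction,
$$\operatorname{Hom}_{\mathcal D}(M,E[j])=\operatorname{Hom}_{D(P)}(M,P[j]).\tag{3.1}$$

**Lemma 3.1** (general position).

1. *If $X_x^{c+1}$ is a summand of $\mathbf M_x$ for all $x\in U$, then there are a locally split monomorphism $X\to\mathbf M$ and a locally split epimorphism $\mathbf M\to X$.*
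2. *Suppose that, for all $x\in U$, we have $H_i(M(x))=0$ for $i>j$ and $\dim H_j(M(x))\le r-c$. Then some $p:M\to E^r[j]$ is injective on $H_j(M(x))$ for all $x\in U$.*

*Proof.* Let $\beta:H\times H'\to H''$ be a bilinear map of finitely generated $P$-modules. For $x\in U$, let $Z_x$ be the closed subset of the affine space $H\otimes\kappa(x)$ where $\beta(a,-)$ is not surjective. We claim that if every $Z_x$ has codimension $>c$, then some $a\in H$ makes $\beta(a,-)$ surjective at all $x\in U$.

Choose a surjection $P^m\to H$. The bad locus in $U\times\mathbb A^m$ is the support of a coherent sheaf, hence closed. Its dimension is at most $c+(m-c-1)<m$. Any $k$-point of $\mathbb A^m$ outside the closure of its image gives the required $a$.

(1) Apply the claim to composition,
$$\operatorname{Hom}(X,\mathbf M)\times\operatorname{Hom}(\mathbf M,X)\to\operatorname{End}(X).$$
The $c+1$ projections $\mathbf M_x\to X_x$ give a linear surjection
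$$\operatorname{Hom}(X,\mathbf M)\otimes\kappa(x)\to(\operatorname{End}(X)\otimes\kappa(x))^{c+1}.$$
It sends $Z_x$ to tuples of non-units. The non-units of a finite-dimensional algebra form a proper closed subset, so $\operatorname{codim}Z_x\ge c+1$. This gives the monomorphism. Interchanging the two Hom modules gives the epimorphism.

(2) Let $T$ be the module (3.1). Computing with a minimal free complex over $O_x$ gives $T\otimes\kappa(x)=H_j(M(x))^*$. The $r$-tuples that fail to span this space have codimension at least $c+1$. Apply the claim to $T^r\times P^r\to T$. ∎

The next construction changes a pair on all of $U$ without changing it at the origin.

**Moves.** Let $\iota:X^c\to\mathbf M$ be a locally split monomorphism. Complete it to a triangle
$$X^c\xrightarrow{\ \iota\ }M\xrightarrow{\ \pi\ }M''\xrightarrow{\ \partial\ }X^c[1].$$
Since $\epsilon\iota=0$, we can write $\epsilon=\epsilon''\pi$. This gives a pair $\mathbf M''$ with $\mathbf M_x\cong\mathbf M''_x\oplus X_x^c$ for $x\in U$.

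Now take any $p:M''\to X[1]$, and define $M'$ by a triangle
$$X^c\to M'\xrightarrow{\ \pi'\ }M''\xrightarrow{\ \partial+(f_1p,\dots,f_cp)\ }X^c[1].$$
We say that $\mathbf M'=(M',\epsilon''\pi')$ is obtained from $\mathbf M$ by a *move*. We write $\operatorname{fib}(p)$ for $\operatorname{cone}(p)[-1]$, made into a pair through its map to $M''$.

**Lemma 3.2.** *We have $G(\mathbf M')(0)\simeq G(\mathbf M)(0)$ as algebras, and $\mathbf M'_x\cong\operatorname{fib}(p)_x\oplus X_x^{c-1}$ for $x\in U$.*

*Proof.* After base change to $k$, the last maps of the two triangles agree. So $M(0)\cong M'(0)$ over $M''(0)$, and hence over $I(0)[1]$.

At $x\in U$ we have $\partial_x=0$, and $(f_1,\dots,f_c)$ is unimodular. So an element of $\mathrm{GL}_c(O_x)$ transforms the last map of the second triangle into $(p,0,\dots,0)$. ∎

**Lemma 3.3** (exchange). *Let $X\to W\to Z\xrightarrow{\gamma}X[1]$ be a triangle in $\mathcal D$. Suppose $X_x^{c(c+1)}\oplus Z_x^{c+1}$ is a summand of $\mathbf M_x$ for all $x\in U$. Then there is a move with*
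$$\mathbf M'_x\oplus X_x\oplus Z_x\cong\mathbf M_x\oplus W_x\qquad(x\in U).$$

*Proof.* Lemma 3.1 gives a locally split monomorphism $X^c\to\mathbf M$. By cancellation, $Z_x^{c+1}$ is a summand of $\mathbf M''_x$. So there is a locally split epimorphism $q:\mathbf M''\to Z$.

Write $\mathbf M''_x\cong\mathbf J\oplus Z_x$, with $q_x$ the projection. For $p=\gamma q$ we get $\operatorname{fib}(p)_x\cong\mathbf J\oplus W_x$. Now apply Lemma 3.2. ∎

Below, $\mathbf J_x$ denotes a pair over $A_x$. These pairs are not assumed to come from a global pair.

**Lemma 3.4.** *For each $e\ge1$ there are an integer $b$ and an object $L\in\mathcal D$, whose fibres over $U$ have homology only in degree $0$, with the following property. If $\mathbf M_x\cong\mathbf J_x\oplus O_x[i]^b$ for all $x\in U$, then finitely many moves lead to a pair with*
$$\mathbf M'_x\cong\mathbf J_x\oplus(E^e\oplus L)_x[i]\qquad(x\in U).$$

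*Proof.* Put $E_w=\operatorname{Hom}_P(A/A^{(>w)},P)$, so that $E_0=P$ and $E_c=E$. There are triangles
$$E_{w-1}\to E_w\to Z_w,\qquad Z_w=\operatorname{Hom}_P(A^{(w)},P),$$
and $A$ acts on $Z_w$ through $P$. By Lemma 2.2, $(Z_w)_x\cong O_x^{a_w}$, where $a_w$ is the Euler characteristic of $A^{(w)}$.

We prove the statement with $E_w$ in place of $E$, by induction on $w$. The case $w=0$ is trivial. For $w>0$, first produce $e+c(c+1)$ copies of $E_{w-1}[i]$, while keeping $(e+c+1)a_w$ further copies of $O_x[i]$. Then apply Lemma 3.3 to the shifted triangle $e$ times. The unused summands form $L$. ∎

**Proposition 3.5.** *There is a pair $\mathbf M$ such that:*

1. *$G(\mathbf M)(0)\simeq R\otimes_k\Lambda$, where $R=k\ltimes V$ and $2\le\dim V<\infty$;*
2. *$M(x)$ has homology only in degrees $0$ and $1$ for all $x\in U$;*
3. *$M_{\mathbb K}\cong N\oplus\mathbb K[1]^\ell$ over $A_{\mathbb K}$, where $N$ has homology only in degree $0$ and $\epsilon$ vanishes on the second summand.*

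*Proof.* Start with $(M_0,\epsilon_0)\oplus\Lambda_P^v$ for a large integer $v$. By (2.1) it satisfies (1) with $V=V_1\oplus\dots\oplus V_c\oplus k^v$. Moves preserve (1). Below, "bounded" and $O(1)$ mean bounded independently of $v$ and $x$.

We claim that for each $j=c,c-1,\dots,1$ and all sufficiently large $v$, moves lead to a pair with
$$\mathbf M_x\cong\mathbf J_x\oplus\bigoplus_{i=0}^jO_x[i]^{n_i}\qquad(x\in U),\tag{3.2}$$
where:

- the $n_i$ are independent of $x$, with $n_j=v\chi_j+O(1)$ and $n_i=v\lambda_i+O(1)$ for $i<j$;
- the closed fibre of $J_x$ has homology of bounded total dimension, lying in degrees $0,\dots,j$.

For $j=c$ this is Lemma 2.2, since $\lambda_c=\chi_c$. Assume the claim for some $j\ge2$.

First apply Lemma 3.3 to the triangle $P[j-1]\to0\to P[j]$, a total of $n_j-c$ times. Each application deletes one copy of $O_x[j]\oplus O_x[j-1]$. This is possible for large $v$, because the number of copies of $O_x[j-1]$ that remain is
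$$v(\lambda_{j-1}-\chi_j)+O(1)=v\chi_{j-1}+O(1),$$
and $\chi_{j-1}>0$. Absorb the remaining $O_x[j]^c$ into $\mathbf J_x$.

There is now a bounded $r$ with $\dim H_j(M(x))\le r-c$ for all $x\in U$. Put $X=E^r[j-1]$. By Lemma 3.4, at the cost of boundedly many copies of $O_x[j-1]$, we can enlarge $\mathbf J_x$ by a bounded amount so that it has $X_x^{c(c+1)}$ as a summand.

Lemma 3.1(1) gives a locally split monomorphism $X^c\to\mathbf M$. With the $n_i$ updated, cancellation gives
$$\mathbf M''_x\cong\mathbf J''_x\oplus\bigoplus_{i<j}O_x[i]^{n_i},\qquad \mathbf J_x\cong\mathbf J_x''\oplus X_x^c.$$
Choose $p:M''\to X[1]=E^r[j]$ as in Lemma 3.1(2). By (3.1), $\operatorname{Hom}(O_x[i],E_x[j])=0$ for $i<j$. So $p_x$ vanishes on the displayed copies of $O_x[i]$.

The move defined by $p$ therefore keeps those copies and replaces $\mathbf J_x$ by $\operatorname{fib}(p_x|J''_x)\oplus X_x^{c-1}$. The closed fibre of this object has homology of bounded dimension. That homology lies in degrees $0,\dots,j-1$, because $p$ is injective on $H_j$. This proves the claim for $j-1$.

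We have reached (3.2) with $j=1$, so (2) holds. For (3), choose a bounded $r\ge\dim H_1(J_{\mathbb K})$ and put $X=E^r$. As before, Lemmas 3.4 and 3.1(1) provide a locally split monomorphism $X^c\to\mathbf M$ with
$$\mathbf M''_{\mathbb K}\cong\mathbf J''\oplus\mathbb K^{n_0}\oplus\mathbb K[1]^{n_1},\qquad\dim H_1(J'')\le r.$$
By (3.1) there is a map $M''_{\mathbb K}\to X_{\mathbb K}[1]$ that is injective on $H_1(J'')$ and zero on the other two summands. A nonzero multiple of it comes from some $p:M''\to X[1]$.

The move defined by $p$ gives (3) with $\ell=n_1$. It preserves (2), since $M'$ is an extension of $M''$ by $X^c$. ∎

## 4. Proof of Theorem B

Let $G=G(\mathbf M)$, with $\mathbf M$ as in Proposition 3.5. It has an augmentation $G\to P$ with nilpotent kernel. By Lemma 2.2, its fibres over $U$ have homology only in degrees $0$ and $1$.

Represent $N$ by a semifree module in degrees $\ge0$. The algebra $G(N,\epsilon|_N)$ over $\mathbb K$ then maps quasi-isomorphically onto its zeroth homology $C$. Hence
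$$G_{\mathbb K}\simeq C\ltimes\mathbb K[1]^\ell,$$
where $C$ is a finite-dimensional local $\mathbb K$-algebra with residue field $\mathbb K$. The Euler characteristic of the fibres of $G$ is constant, and that of $R\otimes_k\Lambda$ is zero. Therefore $\dim_{\mathbb K}C=\ell$.

### Deforming the generic fibre

Let $\mathfrak a$ be the maximal ideal of $C$, and choose $s$ with $\mathfrak a^s=0$. The ideal $\mathfrak b=(t,\mathfrak a)^s$ of $C[t]$ satisfies
$$t^s\in\mathfrak b,\qquad\mathfrak b\subset tC[t],\qquad\mathfrak a\mathfrak b\subset t\mathfrak b.$$
It is free of rank $\ell$ over $\mathbb K[t]$.

Let $\mathcal C_t$ be the algebra $\mathfrak b\hookrightarrow C[t]$, placed in degrees $1$ and $0$. At $t=0$ it specializes to $\mathcal C_0=C\ltimes\mathbb K[1]^\ell$ with zero differential. At every nonzero value of $t$ in $\mathbb K$ it is acyclic.

### Transporting the deformation

We use $C_\infty$-algebras, with no unit required. Such an algebra has operations $m_i$ of arity $i$ and degree $i-2$. Here $m_1$ is a differential, and $m_2$ is a graded-commutative chain map that is associative up to the homotopy $m_3$. We need three standard results.

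**(H1)** A deformation retract of a commutative dg algebra carries a $C_\infty$-structure for which the inclusion extends to an $\infty$-quasi-isomorphism [CG], [LV, §10.3]. The formulas are universal sums over trees, so they apply over any commutative $\mathbb Q$-algebra.

**(H2)** Over a field of characteristic zero, every $C_\infty$-algebra is $\infty$-isomorphic to the direct sum of one with $m_1=0$ and an acyclic complex with $m_i=0$ for $i\ge2$. The first summand is determined up to $\infty$-isomorphism by the quasi-isomorphism type [LV, §10.4].

**(H3)** Over such a field, commutative dg algebras that are quasi-isomorphic as $C_\infty$-algebras are linked by a zigzag of dg algebra quasi-isomorphisms [LV, §11.4]. If both are unital, the zigzag can be made unital: adjoin units, and invert degree zero cycles representing the original unit.

Let $(P_0,\mathfrak m)$ be the local ring $P_{(f)}$. The complex $P_0\otimes_PG$ is the direct sum of a contractible complex and a minimal free complex $F$. Since $F/\mathfrak mF\cong R\otimes_k\Lambda$, the complex $F$ has finite rank and lies in degrees $0,\dots,c$. By (H1) it carries a $C_\infty$-structure $(m_i)$ over $P_0$.

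By (H2) there is an $\infty$-isomorphism $\Phi:F_{\mathbb K}\to\mathcal C_0\oplus Z$, where $Z$ is an acyclic complex with zero higher operations. Identify the graded $\mathbb K[t]$-module $\mathcal C_t$ with $\mathcal C_0[t]$, by the identity modulo $t$.

Transport the structure of $\mathcal C_t\oplus Z[t]$ along $\Phi$; that is, conjugate its codifferential by the coalgebra isomorphism $\Phi$. This gives a $C_\infty$-structure $(m_i(t))$ on $F_{\mathbb K}[t]$ with these properties:

- each $m_i(t)$ is polynomial in $t$, and $m_i(0)=m_i$;
- $m_i(t)=0$ for $i>c+2$, for degree reasons;
- $m_1(t)=\Phi_1^{-1}(d_{\mathcal C_t}\oplus d_Z)\Phi_1$.

In particular, $m_1(t)$ agrees with $m_1$ on $F_j$ for $j\ge2$, and it is exact for every nonzero value of $t$.

Only finitely many coefficients in $\mathbb K$ occur in the $m_i(t)$. Choose a common denominator $0\ne\delta\in\mathfrak m^2$, and put $m_i^+=m_i(\delta^2)$. Then $F^+=(F,m_i^+)$ is a $C_\infty$-algebra over $P_0$ satisfying
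$$F^+/\delta F^+=F/\delta F,\qquad H(F^+_{\mathbb K})=0.\tag{4.1}$$

### The complex $F^+$ is a resolution

Let $\mathfrak p\ne\mathfrak m$ be a prime of $P_0$. For $j\ge2$,
$$H_j(F^+\otimes\kappa(\mathfrak p))=H_j(F\otimes\kappa(\mathfrak p))=0.$$
So $F^+_{\mathfrak p}$ is homotopy equivalent to a free complex in degrees $1$ and $0$. The differential of that complex is injective, since it is bijective over $\mathbb K$.

Thus $H_j(F^+)$ has finite length for all $j>0$. The complex $F^+$ has length $c=\operatorname{depth}P_0$. By the acyclicity lemma [PS, I.1.8], $H_j(F^+)=0$ for all $j>0$.

### The ring $Q$

Put $Q=H_0(F^+)$. The operation $m_2^+$ gives it a commutative, associative, $P_0$-bilinear product, and $Q/\mathfrak mQ=R$.

Let $e\in Q$ lift $1\in R$. By Nakayama's lemma, multiplication by $e$ is surjective. Choose $u$ with $ue=e$. Then $u(eq)=eq$ for all $q$, so $u$ is an identity element. Thus $Q$ is a finite $P_0$-algebra, and it is local because $R$ is. This proves (1).

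There are quasi-isomorphisms of $C_\infty$-algebras over $k$
$$\operatorname{Kos}(f;Q)\longleftarrow\operatorname{Kos}(f;P_0)\otimes_{P_0}F^+\longrightarrow k\otimes_{P_0}F^+=k\otimes_{P_0}F\longrightarrow G(0).$$
Since $G(0)\simeq R\otimes_k\Lambda$, part (2) follows from (H3).

By (4.1), $Q/\delta Q\cong H_0(G)\otimes_PP_0/(\delta)$. So the augmentation of $G$ gives a surjection of $P_0$-algebras $Q\to P_0/(\delta)$. As $\delta\in\mathfrak m^2$, the $f_i$ are independent in $\mathfrak n/\mathfrak n^2$.

The surjection also gives $\dim Q\ge c-1$, and equality holds because $Q_{\mathbb K}=0$. Finally, $(0:_Q(f))=H_c(f;Q)\cong R$ is nonzero of finite length, so $\operatorname{depth}Q=0$. This proves (3). ∎

## 5. Proofs of Theorem A and Corollary C

Let $Q$ be as in Theorem B. Choose cycles $\tilde z_i$ in $K=\operatorname{Kos}(f;Q)$ representing the $z_i$. For $\Sigma\subset\{1,\dots,h\}$, form the Tate construction
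$$T_\Sigma=K[u_i: i\in\Sigma],\qquad |u_i|=d_i+1,\qquad du_i=\tilde z_i.$$

**Lemma 5.1.** *$T_\Sigma$ is a minimal complex of free $Q$-modules, and $H(T_\Sigma)\cong R\otimes_k\bigwedge(z_i:i\notin\Sigma)$.*

*Proof.* The $f_i$ are independent modulo $\mathfrak n^2$, so every cycle of positive degree in $K$ lies in $\mathfrak nK$. This gives minimality.

Filter $T_\Sigma$ by polynomial degree in the $u_i$. The first page of the spectral sequence is $(R\otimes_k\Lambda)[u_i:i\in\Sigma]$, with $d^1u_i=z_i$. In characteristic zero, $\bigwedge(z_i)[u_i]$ has homology $k$. So the second page is the stated module, concentrated in filtration degree $0$. ∎

**Proof of Theorem A.** Put $d=n-1$. Let $\Lambda$ have $d$ generators of degree $1$ and one generator of degree $d$. Then $c=2d$, and
$$\sum_j\chi_jt^{j-1}=(1+t)^{d-1}(1+t^d)$$
has positive coefficients in all degrees $0,\dots,2d-1$. So Theorem B applies.

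By Lemma 5.1, $T=T_{\{1,\dots,h\}}$ is a free dg algebra resolution of $R$ over $Q$. It has $2n-2$ variables of degree $1$, $n-1$ variables of degree $2$, and one variable of degree $n$.

In characteristic zero such a resolution computes the cotangent complex: $\mathbb L_{R/Q}\simeq R\otimes_T\Omega_{T/Q}$ [Qu, Theorem 9.5]. This complex is free over $R$ on the variables. It is zero in degree $n-1$ and in degrees $>n$, which gives the assertions about André–Quillen homology. ∎

**Proof of Corollary C.**

(1) Let $\Lambda$ have $c\ge2$ generators of degree $1$. Then $\chi_j=\binom{c-1}{j-1}>0$. By Theorem B, the ideal $(f)$ is q.c.i. and $\mathfrak n$-primary, of grade $0$ and height $c-1$.

By [AHS, Theorem 2.5], $\operatorname{Hom}_Q(R,Q)\cong R$ and $\operatorname{Ext}^{>0}_Q(R,Q)=0$. The biduality map of $R$ is injective because $R$ embeds in $Q$. It is then bijective by a length count. So $R$ is totally reflexive.

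(2) Take $(d_1,d_2,d_3,d_4)=(1,1,1,3)$, so that $c=6$. The minimal complex $T_{\{4\}}$ has no homology above degree $3$. Its ranks are the coefficients of
$$\frac{(1+t)^6}{1-t^4}=1+6t+15t^2+20t^3+16t^4+12t^5+16t^6+20t^7+\cdots.$$
The cokernel of its differential from degree $4$ to degree $3$ has the stated Betti numbers.

(3) Keep the ring of (2). Let $B$ be the localization at the origin of
$$k[f_i,a_{i1},a_{i2}:1\le i\le6]\Big/\Big(\sum_ia_{i1}f_i,\ \sum_ia_{i2}f_i\Big).$$
This is a complete intersection of codimension two. Sending $a_{ij}$ to the $i$th coefficient of $\tilde z_j$ defines a finite local map $B\to Q$.

By Tate's theorem [Ta, Theorem 4], $\operatorname{Kos}(f;B)[u_1,u_2]$ resolves $B/(f)$. Hence
$$\operatorname{Tor}^B(Q,B/(f))=H(T_{\{1,2\}})\cong R\otimes_k\textstyle\bigwedge(z_3,z_4).$$
This is nonzero exactly in degrees $0,1,3,4$, so $\operatorname{Tor}_2=0\ne\operatorname{Tor}_3$. Since $B/(f)$ is regular, $Q\otimes^{\mathbf L}_Bk$ also has bounded homology. Thus $\operatorname{pd}_BQ<\infty$.

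(4) Take the ring of Theorem A. The homotopy Lie algebra $\pi^*$ is the shifted dual of the variables in a minimal model, and its bracket is dual to the quadratic part of the differential [Av1], [Av2, §10.2].

The $f_i$ are part of a minimal generating set of $\mathfrak n$. So a minimal model of $\widehat Q$ reduces modulo $(f)$ to a minimal model of $K$. Therefore $\pi^*(K)$ is an ideal of $\pi^*(Q)$ containing $\pi^{\ge2}(Q)$. By Theorem B(2),
$$\pi^*(K)\cong\pi^*(R)\times\pi^*(\Lambda).$$
The first factor is free on $\dim V\ge2$ generators, so its centre is zero. The second factor is abelian, with a basis in the even degrees $d_i+1$.

Thus $\pi^*(\Lambda)$ is the centre of the ideal $\pi^*(K)$, and so it is itself an ideal of $\pi^*(Q)$. It lies in even degrees, so it commutes with $\pi^1(Q)$. It is therefore central in $\pi^*(Q)$, and it is nonzero in degree $n$. ∎

The rings $Q$ in Theorem A are not Cohen–Macaulay. The construction does not decide Quillen's conjecture for Cohen–Macaulay rings, or for positively graded algebras, in characteristic zero.
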